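\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Non-unitary representations of lattices]{Intertwining operators and non-unitary representations of lattices in semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the restriction to lattices of non-unitary representations of semisimple Lie groups. We show that every non-tempered Langlands quotient stays irreducible on every irreducible lattice. This extends the Cowling--Steger theorem from the unitary dual to the admissible dual. We also find the exponents $p$ for which the $L^p$-boundary representation of $\mathrm{SL}_n(\mathbb Z)$ is irreducible.
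\end{abstract}

\subjclass{Primary 22E46, 22E40; Secondary 43A15, 43A90}
\keywords{Lattices, Langlands quotients, $L^p$-boundary representations, radial property RD, irreducibility.}
\maketitle

\section{Introduction}

Let $G$ be a connected linear semisimple Lie group without compact factors, and let $\Gamma$ be an irreducible lattice in $G$, cocompact or not. Fix a maximal compact subgroup $K$ and a minimal parabolic subgroup $P=MAN$. Take a parabolic subgroup $Q=M_QA_QN_Q$ containing $P$, an irreducible tempered representation $\tau$ of $M_Q$, and a complex linear form $\lambda$ on $\fa_Q$. Then $G$ acts on vector-valued functions by
\begin{equation}\label{rep}
[\pi(g)F](x)=F(g^{-1}x),\qquad\text{where } F(xman)=e^{-(\lambda+\rho_Q)(\log a)}\tau(m)^{-1}F(x).
\end{equation}
We write $\cH=\cH(Q,\tau,\lambda)$ for the Hilbert space of such functions, with the norm of $L^2(K)$. The representation is called \emph{standard} if $\re\lambda$ is strictly positive on the roots of $N_Q$. In that case there is an intertwining operator $\cI$, see Subsection \ref{standard}, and we let $\cH_0$ be the closure of its kernel. The \emph{Langlands quotient} $J=\cH/\cH_0$ is irreducible. Up to infinitesimal equivalence, every irreducible admissible representation of $G$ arises in this way, and the tempered ones are those with $Q=G$. Throughout, irreducible means topologically irreducible.

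\emph{Which irreducible representations of $G$ remain irreducible on $\Gamma$?} The finite-dimensional ones do, by Borel's density theorem \cite{Bo}. For $G$ simple, Cowling and Steger \cite{CS} proved that an irreducible unitary representation does, unless it is square integrable. Their proof computes the commutant of $\Gamma$. Without unitarity this is not enough, because an invariant subspace need not have an invariant complement. The infinite-dimensional non-unitary results that we know of concern spherical representations in rank one: see \cite{FP}, \cite{MZ} for free groups, \cite{BPi} for hyperbolic groups, and Boyer--Paoli \cite{BP} for $L^p$-boundary representations of hyperbolic groups and rank one lattices. In higher rank, lattice averages of the unitary boundary representation are studied in \cite{BLP} and \cite{BBP}, following Bader and Muchnik \cite{BM}.

In this paper we answer the question for all Langlands quotients, in every rank.

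\begin{theo}\label{main}
Let $\cH=\cH(Q,\tau,\lambda)$ be a standard representation with $Q\neq G$.
\begin{enumerate}
\item Every proper closed $\Gamma$-invariant subspace of $\cH$ is contained in $\cH_0$. Thus $J$ is irreducible under $\Gamma$, and $\cH$ is irreducible under $\Gamma$ if and only if $\cI$ is injective.
\item The linear span of the image of $\Gamma$ is strongly dense in the algebra of bounded operators on $J$.
\item Let $J'$ be any Langlands quotient, possibly tempered. A bounded operator $J\to J'$ or $J'\to J$ that intertwines $\Gamma$ also intertwines $G$.
\end{enumerate}
\end{theo}

The tempered representations are unitary, so \cite{CS} applies to them. We obtain a statement that covers the whole admissible dual.

\begin{coro}\label{dual}
Let $G$ be simple. Every irreducible admissible representation of $G$ outside the discrete series has a realization on a Hilbert space, namely its Langlands quotient, whose restriction to every lattice is irreducible.
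\end{coro}

\begin{remark}
The realization has to be specified. Remark \ref{sharp} describes an irreducible Hilbert representation of a group without discrete series that is reducible on cocompact lattices.
\end{remark}

For the principal series we allow any chamber and any Lebesgue exponent. Given an irreducible unitary representation $\sigma$ of $M$ and $\lambda\in\fa_{\mathbb C}^*$, let $L^r(\sigma,\lambda)$ be the representation \eqref{rep} with $Q=P$ and $\tau=\sigma$, completed for the norm of $L^r(K)$.

\begin{theo}\label{principal}
Let $1<r<\infty$ and $\re\lambda\neq0$. Then $L^r(\sigma,\lambda)$ is irreducible under $\Gamma$ if and only if it is irreducible under $G$.
\end{theo}

In particular, the isometric representation of $\mathrm{SL}_3(\mathbb Z)$ on $L^p$ of the flag manifold, $1<p<\infty$, is irreducible exactly when $p\notin\{4/3,4\}$. See Theorem \ref{boundary}.

\subsection*{Notation}
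Haar measure is normalized so that $G/\Gamma$ has volume $1$, and $\delta_g$ is the Dirac mass at $g$. If $\pi$ is a strongly continuous representation of $G$ on a Banach space and $f\in C_c(G)$, we put
$$\pi(f)=\int_Gf(g)\pi(g)\,dg,\qquad \pi_\Gamma(f)=\sum_{\gamma\in\Gamma}f(\gamma)\pi(\gamma).$$
Pairings with the dual space are bilinear, and $T^t$ is the transpose of $T$. For a real $\nu\in\fa^*$, let $\pi_\nu$ be the representation \eqref{rep} with $Q=P$, $\tau$ trivial and $\lambda=\nu$, acting on functions on $K/M=G/P$. Its spherical function is
$$\phi_\nu(g)=\langle\pi_\nu(g)\one,\one\rangle>0 .$$

We say that $\pi$ has \emph{property $(R_\nu)$} if the following holds. For every nonnegative $\chi\in C_c(G)$ there is $C>0$ such that, for all $g\in G$ and $f\in C_c(G)$,
\begin{equation}\label{R}
|f|\le\chi*\delta_g*\chi\quad\Longrightarrow\quad\|\pi(f)\|+\|\pi_\Gamma(f)\|\le C\phi_\nu(g).
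\end{equation}
This property passes to closed $G$-invariant subspaces and to the quotients by them.

\subsection*{Convergence results}
The theorems above come from the following comparison between sums over $\Gamma$ and integrals over $G$.

\begin{theorem}\label{conv}
Let $\pi$ be a representation of $G$ on a reflexive Banach space $E$, with property $(R_\nu)$. Let $\psi_1,\psi_2\in C_c(G)$ and set $f_g=\psi_1*\delta_g*\psi_2$. Then for all $v\in E$ and $w\in E^*$,
$$\frac{\langle\pi_\Gamma(f_g)v,w\rangle-\langle\pi(\psi_1)\pi(g)\pi(\psi_2)v,w\rangle}{\phi_\nu(g)}\longrightarrow0\qquad\text{as }g\to\infty\text{ in }G.$$
\end{theorem}

No regularity is assumed on $v$ and $w$. This matters, since a $\Gamma$-invariant subspace is not known in advance to contain a smooth vector. The idea that makes it possible is taken from \cite{BP}: bound the positive averages on $L^1$ and $L^\infty$ by the spherical function, interpolate, and use the resulting uniform bound to extend a limit from a dense subspace. We combine it with Herz's majorization \cite{He} and with counting by mixing, as in \cite{EM}. We then average along the direction of the Langlands parameter, which may be singular. In that direction the matrix coefficients of $J$ are as large as $\phi_\nu$.

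\subsection{Structure of the paper}
Section \ref{sec2} recalls the facts we use on spherical functions, admissible representations and mixing. Section \ref{sec3} establishes property $(R_\nu)$ for induced representations. Theorems \ref{conv}, \ref{main} and \ref{principal} are proved in Section \ref{sec4}. Section \ref{sec5} treats $L^p$-boundary representations and shows what can fail for other realizations.

\section{Preliminaries on representations}\label{sec2}

Our general references are \cite{Kn} and \cite{Wa}, and we follow the conventions of \cite{Kn}. We identify $\fa$ with $\fa^*$ by the Killing form. A linear form on $\fa_Q$ is extended to $\fa$ by zero on $\fa\cap\fm_Q$. The half-sums of positive roots satisfy $\rho=\rho_Q$ on $\fa_Q$.

\subsection{Spherical functions}
The operators $\pi_\nu(g)$ preserve positivity, and $\pi_\nu(g)^t=\pi_{-\nu}(g^{-1})$. Hence $\phi_{-\nu}(g^{-1})=\phi_\nu(g)$. The function $\phi_\nu$ depends only on the Weyl group orbit of $\nu$, and so does property $(R_\nu)$.

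If $S\subset G$ is compact, the functions $\pi_{\pm\nu}(y)\one$ with $y\in S\cup S^{-1}$ lie between two positive constants. Since $\phi_\nu(xgy)=\langle\pi_\nu(g)\pi_\nu(y)\one,\pi_{-\nu}(x^{-1})\one\rangle$, positivity gives
\begin{equation}\label{harnack}
\phi_\nu(xgy)\le C_S\,\phi_\nu(g)\qquad(x,y\in S,\ g\in G).
\end{equation}
For $\nu$ and $H$ in the closed positive chamber we have Harish-Chandra's estimate \cite[Proposition 7.15]{Kn}
\begin{equation}\label{HC}
\phi_\nu(\exp H)\le C(1+|H|)^de^{(\nu-\rho)(H)},
\end{equation}
where $d$ depends only on $G$.

\subsection{Admissible representations}
A Banach representation $(\pi,E)$ is \emph{admissible} if each $K$-type has finite multiplicity. By Harish-Chandra, its closed $G$-invariant subspaces correspond to the submodules of its $(\mathfrak g,K)$-module of $K$-finite vectors. Its $K$-finite matrix coefficients depend only on that module \cite[Sections 3.3--3.4]{Wa}.

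Given finitely many $K$-finite vectors in $E$ and $E^*$, there is a central idempotent $e\in C(K)$, attached to a finite set of $K$-types, such that $\pi(e)$ and $\pi(e)^t$ fix them. The projection $\pi(e)$ has finite rank. We write $u\otimes w$ for the operator $x\mapsto\langle x,w\rangle u$.

\begin{lemma}\label{rankone}
Let $E$ be irreducible and admissible, and let $u\in E$ and $w\in E^*$ be $K$-finite. Then $u\otimes w=\pi(\psi)$ for some $\psi\in C_c(G)$.
\end{lemma}

\begin{proof}
Choose $e$ fixing $u$ and $w$. For a nonzero $x\in\pi(e)E$, the space $\pi(C_c(G))x$ is dense in $E$. Hence the algebra $\pi(e*C_c(G)*e)$ acts irreducibly on the finite-dimensional space $\pi(e)E$. By Burnside's theorem it contains every operator of the form $\pi(e)T\pi(e)$, and $u\otimes w$ has this form.
\end{proof}

\subsection{Standard representations and the intertwiner}\label{standard}
Let $\cH(Q,\tau,\lambda)$ be standard, and let $\overline N_Q$ be opposite to $N_Q$. For $K$-finite $F$ put
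$$\cI F(x)=\int_{\overline N_Q}F(x\bar n)\,d\bar n .$$
We use the following results of Langlands, see \cite[Lemma 7.23, Theorems 7.24 and 8.54]{Kn}.

\begin{theorem}\label{langlands}
The integral converges and defines a nonzero intertwining operator. Moreover:
\begin{enumerate}
\item Every proper closed $G$-invariant subspace of $\cH$ lies in $\cH_0$, and $\cH_0\ne\cH$.
\item Every irreducible admissible representation of $G$ is infinitesimally equivalent to a Langlands quotient, for a triple $(Q,\tau,\lambda)$ that is unique up to equivalence of $\tau$.
\item Let $F,F'\in\cH$ be $K$-finite, let $m\in M_Q$, and let $H\in\fa_Q$ be strictly positive on the roots of $N_Q$. Denoting inner products by $(\cdot\,|\,\cdot)$,
$$\lim_{s\to+\infty}e^{s(\rho_Q-\lambda)(H)}\big(\pi(m\exp sH)F\,\big|\,F'\big)=\big(\tau(m)\,\cI F(1)\,\big|\,F'(1)\big).$$
\end{enumerate}
\end{theorem}

We call $\nu=\re\lambda\in\fa^*$ the \emph{exponent} of the irreducible representation in (2). It lies in the closed positive chamber, and it is zero if and only if $Q=G$.

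\begin{lemma}\label{growth}
Let $V$ be an irreducible admissible representation with exponent $\nu\neq0$. There are a $K$-finite matrix coefficient $c$ of $V$ and a sequence $g_n\to\infty$ in $G$ such that
$$\liminf_{n\to\infty}\frac{|c(g_n)|}{\phi_{\nu'}(g_n)}>0$$
for every $\nu'$ in the closed positive chamber with $|\nu'|\le|\nu|$.
\end{lemma}

\begin{proof}
We may assume that $V=\cH/\cH_0$ with $\cH=\cH(Q,\tau,\lambda)$. Choose $K$-finite vectors $F\notin\cH_0$ and $0\ne F'\perp\cH_0$. After translating them by elements of $K$, we have $\cI F(1)\ne0$ and $F'(1)\neq0$. Since $\tau$ is irreducible, there is $m\in M_Q$ with $(\tau(m)\cI F(1)\,|\,F'(1))\neq0$. The function $c(g)=(\pi(g)F\,|\,F')$ is a $K$-finite coefficient of $V$.

Let $H\in\fa_Q$ be the vector dual to $\nu$. It is strictly positive on the roots of $N_Q$. Put
$$g_n=m\exp(nH),\qquad N_n=e^{n(\nu-\rho)(H)}.$$
By Theorem \ref{langlands}(3), $|c(g_n)|/N_n$ has a positive limit. In view of \eqref{harnack}, it remains to prove that $\phi_{\nu'}(\exp nH)=O(N_n)$.

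If $\nu'\neq\nu$, then $\nu'(H)<|\nu|^2=\nu(H)$, and \eqref{HC} gives the bound. Suppose that $\nu'=\nu$. Let $\tau_0$ be the representation of $M_Q$ unitarily induced from the trivial character of $P\cap M_Q$. It is tempered, and it is irreducible by \cite{Ko}. By induction in stages, $\phi_\nu$ is the coefficient of the $K$-fixed unit vector of the standard representation $\cH(Q,\tau_0,\nu)$. So the bound follows from Theorem \ref{langlands}(3) again.
\end{proof}

\subsection{Mixing}
Let $\theta\in C_c(G)$ be nonnegative with integral $1$. Define $\Theta(x\Gamma)=\sum_\gamma\theta(x\gamma)$ and
$$k_\theta(h)=\int_{G/\Gamma}\Theta(h^{-1}z)\Theta(z)\,dz=\sum_{\gamma\in\Gamma}\int_G\theta(h^{-1}x\gamma)\theta(x)\,dx .$$
The change of variable $y=h^{-1}x\gamma$ gives, for every $\Phi\in C_c(G)$,
\begin{equation}\label{unfold}
\int_G\Phi(h)k_\theta(h)\,dh=\sum_{\gamma\in\Gamma}\int_G\int_G\Phi(x\gamma y^{-1})\theta(x)\theta(y)\,dx\,dy .
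\end{equation}
As $\Gamma$ is irreducible and $G$ has no compact factor, the Howe--Moore theorem \cite{HM} yields
\begin{equation}\label{mixing}
k_\theta(h)\longrightarrow1\qquad\text{as }h\to\infty\text{ in }G.
\end{equation}

\section{Interpolation and radial estimates for induced representations}\label{sec3}

\subsection{Positive averages on the boundary}
We begin with a bound on $L^\infty$. It uses only that $\Gamma$ is discrete. For $\nu=0$, bounds of this kind appear in \cite{BM} and \cite{BLP}.

\begin{lemma}\label{Linfty}
Let $\nu\in\fa^*$ and let $\chi\in C_c(G)$ be nonnegative. There is $C>0$ such that, for every $g\in G$, the function $b_g=\chi*\delta_g*\chi$ satisfies
$$\pi_\nu(b_g)\one\le C\phi_\nu(g)\one,\qquad\sum_{\gamma\in\Gamma}b_g(\gamma)\pi_\nu(\gamma)\one\le C\phi_\nu(g)\one .$$
In particular $\sum_\gamma b_g(\gamma)$ is bounded independently of $g$.
\end{lemma}

\begin{proof}
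Choose a compact neighborhood $U$ of the identity such that the sets $\gamma U$, $\gamma\in\Gamma$, are disjoint. Choose a nonnegative bi-$K$-invariant $\chi'\in C_c(G)$ with $\chi'(zy)\ge\chi(z)$ for all $z\in G$ and $y\in U$. Put $b'_g=\chi'*\delta_g*\chi'$. Then
$$b_g(h)\le b_g'(hy)\qquad(h\in G,\ y\in U).$$
The operator $\pi_\nu(\chi')$ is a scalar multiple $\kappa\,\one\otimes\one$ of the projection onto the constants. Therefore
$$\pi_\nu(b_g')\one=\kappa^2\phi_\nu(g)\one,$$
which proves the first inequality.

There is $C_U$ with $\one\le C_U\,\pi_\nu(y)\one$ for all $y\in U$. By positivity, $\pi_\nu(\gamma)\one\le C_U\,\pi_\nu(\gamma y)\one$. Averaging over $y\in U$ and summing over $\gamma$, we get
$$\sum_{\gamma}b_g(\gamma)\pi_\nu(\gamma)\one\le\frac{C_U}{\operatorname{vol}(U)}\int_{\Gamma U}b'_g(h)\pi_\nu(h)\one\,dh\le\frac{C_U\kappa^2}{\operatorname{vol}(U)}\phi_\nu(g)\one .$$
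For the last assertion take $\nu=-\rho$, so that $\pi_\nu(h)\one=\one$ for all $h$.
\end{proof}

The next step is the argument of \cite{BP}.

\begin{prop}\label{RT}
With the same notation, let $B$ be either $\pi_\nu(b_g)$ or $\sum_\gamma b_g(\gamma)\pi_\nu(\gamma)$. There is $C>0$, independent of $g$, such that
$$\|B\|_{L^r\to L^r}\le C\phi_\nu(g)\qquad(1\le r\le\infty).$$
\end{prop}

\begin{proof}
After increasing $\chi$, we may assume that $\chi(x^{-1})=\chi(x)$. Since $B$ is positive, its norm on $L^\infty$ is $\|B\one\|_\infty$ and its norm on $L^1$ is $\|B^t\one\|_\infty$. The operator $B^t$ has the same form as $B$, with $(\nu,g)$ replaced by $(-\nu,g^{-1})$. By Lemma \ref{Linfty} and the identity $\phi_{-\nu}(g^{-1})=\phi_\nu(g)$, both norms are at most $C\phi_\nu(g)$. The Riesz--Thorin theorem concludes the proof.
\end{proof}

\subsection{Majorization}
We now compare induced representations with $\pi_\nu$, by Herz's method \cite{He}. In the second part it is essential that $\tau$ be tempered. This is what allows a comparison on $G/P$ rather than on $G/Q$.

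\begin{lemma}\label{herz}
Let $\mu$ be a compactly supported complex measure on $G$, and let $\nu=\re\lambda$.
\begin{enumerate}
\item Let $\sigma$ be any unitary representation of $P$ and let $\lambda\in\fa^*_{\mathbb C}$. Let $\pi$ be induced from $\sigma\otimes e^\lambda$, with the norm of $L^r(K)$. Then $\|\pi(\mu)\|\le\|\pi_\nu(|\mu|)\|_{L^r\to L^r}$.
\item Let $\pi$ be the representation on $\cH(Q,\tau,\lambda)$. Then $\|\pi(\mu)\|\le\|\pi_\nu(|\mu|)\|_{L^2\to L^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $F$ belongs to the space of $\pi$, its pointwise norm $|F|$ belongs to the space of $\pi_\nu$. The two functions have the same $L^r$ norm, and $|\pi(g)F|=\pi_\nu(g)|F|$. Hence $|\pi(\mu)F|\le\pi_\nu(|\mu|)|F|$.

(2) Let $\tau'$ be a countable multiple of the regular representation of $M_Q$. Define $\pi'$ by \eqref{rep}, with $\tau'$ in place of $\tau$. We first show that $\|\pi(\mu)\|\le\|\pi'(\mu)\|$.

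Choose a Borel section $s:G/Q\to K$, and write
$$g^{-1}s(x)=s(g^{-1}x)\,m(g,x)\,a(g,x)\,n(g,x)$$
according to $Q=M_QA_QN_Q$. Then $\pi$ acts on square integrable functions on $G/Q$ with values in the space of $\tau$, by
$$[\pi(g)F](x)=e^{-(\lambda+\rho_Q)(\log a(g,x))}\,\tau(m(g,x))^{-1}F(g^{-1}x).$$
The same formula holds for $\pi'$. When $g$ lies in the support of $\mu$, the elements $m(g,x)$ and $a(g,x)$ stay in compact sets.

Let $F$ and $F'$ take finitely many values $u_1,\dots,u_k$. The numbers $(\pi(\mu)F\,|\,F')$, $\|F\|$ and $\|F'\|$ are determined by the level sets of $F,F'$ and by the functions $m\mapsto(\tau(m)u_i\,|\,u_j)$ on a fixed compact subset of $M_Q$. They depend continuously on these functions for uniform convergence. Since $\tau$ is tempered, it is weakly contained in the regular representation \cite{CHH}. So these functions are simultaneous uniform limits, on that compact set, of functions $(\tau'(m)u'_i\,|\,u'_j)$. Replacing $u_i$ by $u_i'$ and passing to the limit gives
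$$|(\pi(\mu)F\,|\,F')|\le\|\pi'(\mu)\|\,\|F\|\,\|F'\|.$$
Such functions $F,F'$ are dense, which proves the claim.

Finally, $\tau'$ is unitarily induced from a multiple $\sigma$ of the regular representation of $P\cap M_Q$. Extend $\sigma$ to $P=(P\cap M_Q)A_QN_Q$, trivially on $A_QN_Q$. Induction in stages identifies $\pi'$ with the representation induced from $\sigma\otimes e^\lambda$ on $P$, isometrically for the $L^2(K)$ norms. Now apply (1) with $r=2$.
\end{proof}

\begin{theorem}\label{radial}
The representations $L^r(\sigma,\lambda)$, for $1<r<\infty$, and $\cH(Q,\tau,\lambda)$ have property $(R_{\re\lambda})$. In particular, a Langlands quotient with exponent $\nu$ has property $(R_\nu)$.
\end{theorem}

\begin{proof}
Let $|f|\le b_g$. Apply Lemma \ref{herz} to the measures $f(h)\,dh$ and $\sum_\gamma f(\gamma)\delta_\gamma$. By positivity, the resulting bounds can only increase when $|f|$ is replaced by $b_g$. Proposition \ref{RT} then gives \eqref{R}.
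\end{proof}

\section{Proofs}\label{sec4}

\begin{proof}[Proof of Theorem \ref{conv}]
Set $D_g=\pi_\Gamma(f_g)-\pi(f_g)$. We must show that $\langle D_gv,w\rangle=o(\phi_\nu(g))$.

\smallskip
\textbf{Step 1:} Reduction to regular vectors.

By $(R_\nu)$, the operators $D_g/\phi_\nu(g)$ are uniformly bounded. The vectors $\pi(\alpha)v_0$, with $\alpha\in C_c(G)$ and $v_0\in E$, span a dense subspace of $E$. The functionals $\pi(\beta)^tw_0$, with $\beta\in C_c(G)$ and $w_0\in E^*$, separate the points of $E$. As $E$ is reflexive, they span a norm dense subspace of $E^*$. So we may assume that
$$v=\pi(\alpha)v_0,\qquad w=\pi(\beta)^tw_0 .$$
After scaling, $\psi_1,\psi_2,\alpha,\beta$ are bounded by $1$, and $v_0,w_0$ have norm at most $1$. Put
$$c(h)=\langle\pi(h)v,w\rangle=\langle\pi(\beta*\delta_h*\alpha)v_0,w_0\rangle,\qquad\Phi_g=f_g\,c .$$
Then $\langle D_gv,w\rangle=\sum_\gamma\Phi_g(\gamma)-\int_G\Phi_g$.

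\smallskip
\textbf{Step 2:} Oscillation of $\Phi_g$.

Fix a compact symmetric neighborhood $U_0$ of the identity. Let $S_0$ be the union of the supports of $\psi_1,\psi_2,\alpha,\beta$. Fix a nonnegative $\chi\in C_c(G)$ with $\chi\geq1$ on $U_0S_0U_0$, and put $b_g=\chi*\delta_g*\chi$. Below, $C$ denotes constants that do not depend on $g$, $h$ or $\varepsilon$.

Let $\varepsilon>0$. By uniform continuity there is a symmetric neighborhood $U\subset U_0$ of the identity with the following property. For $x\in U$ and each $\psi\in\{\psi_1,\psi_2,\alpha,\beta\}$,
$$|\delta_x*\psi-\psi|\le\varepsilon\chi,\qquad|\psi*\delta_x-\psi|\le\varepsilon\chi .$$
All these translates are also bounded by $\chi$. Let $x,y\in U$. We have
$$f_g(xhy^{-1})=\big((\delta_{x^{-1}}*\psi_1)*\delta_g*(\psi_2*\delta_y)\big)(h),$$
and therefore
\begin{equation}\label{oscf}
|f_g(xhy^{-1})|\le b_g(h),\qquad|f_g(xhy^{-1})-f_g(h)|\le2\varepsilon\,b_g(h).
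\end{equation}
Similarly, $c(xhy^{-1})$ is the coefficient at $(v_0,w_0)$ of the operator attached to the function $(\beta*\delta_x)*\delta_h*(\delta_{y^{-1}}*\alpha)$. This function differs from $\beta*\delta_h*\alpha$ by at most $2\varepsilon\,b_h$. So $(R_\nu)$ gives
\begin{equation}\label{oscc}
|c(h)|\le C\phi_\nu(h),\qquad|c(xhy^{-1})-c(h)|\le C\varepsilon\,\phi_\nu(h).
\end{equation}
The support of $b_g$ lies in $SgS$, where $S$ is the support of $\chi$. On this set $\phi_\nu(h)\le C\phi_\nu(g)$, by \eqref{harnack}. Combining \eqref{oscf} and \eqref{oscc}, we obtain for all $h\in G$ and $x,y\in U$
\begin{equation}\label{osc}
|\Phi_g(h)|\le C\phi_\nu(g)\,b_g(h),\qquad|\Phi_g(xhy^{-1})-\Phi_g(h)|\le C\varepsilon\,\phi_\nu(g)\,b_g(h).
\end{equation}

\smallskip
\textbf{Step 3:} Passing to the limit.

Take $\theta$ as in \eqref{unfold}, supported in $U$. By \eqref{unfold}, \eqref{osc} and the last assertion of Lemma \ref{Linfty},
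$$\Big|\sum_\gamma\Phi_g(\gamma)-\int_G\Phi_gk_\theta\Big|\le C\varepsilon\,\phi_\nu(g)\sum_\gamma b_g(\gamma)\le C\varepsilon\,\phi_\nu(g).$$
Since $\int b_g=(\int\chi)^2$, the first inequality of \eqref{osc} gives
$$\Big|\int_G\Phi_gk_\theta-\int_G\Phi_g\Big|\le C\phi_\nu(g)\sup_{h\in SgS}|k_\theta(h)-1| .$$
The supremum tends to $0$ as $g\to\infty$, by \eqref{mixing}. Thus $\limsup_{g\to\infty}|\langle D_gv,w\rangle|/\phi_\nu(g)\le C\varepsilon$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Invariant subspaces}
Let $W$ be a closed $\Gamma$-invariant subspace of a representation $(\pi,E)$ of $G$. It lies between the two closed $G$-invariant subspaces
$$W^-=\bigcap_{g\in G}\pi(g)W,\qquad W^+=\overline{\operatorname{span}}\ \pi(G)W .$$

\begin{prop}\label{sandwich}
Let $E$ be reflexive and admissible, with property $(R_\nu)$ for some $\nu\neq0$ in the closed positive chamber. Then no irreducible subquotient of $W^+/W^-$ has exponent $\nu$.
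\end{prop}

\begin{proof}
Suppose that $W^-\subset E_2\subset E_1\subset W^+$ are closed $G$-invariant subspaces, and that $E_1/E_2$ is irreducible with exponent $\nu$. Let $c$ and $(g_n)$ be given by Lemma \ref{growth} for $E_1/E_2$. We can write $c(g)=\langle\pi(g)u,w\rangle$, where $u\in E_1$ and $w\in E_2^\perp\subset E^*$ are $K$-finite. Indeed, it suffices to lift the vector, extend the functional, and project both onto the relevant $K$-types. Choose an idempotent $e$ fixing $u$ and $w$.

The vectors $\pi(\psi)v$, with $\psi\in C_c(G)$ and $v\in W$, span a dense subspace of $W^+$. Their images under $\pi(e)$ therefore span the finite-dimensional space $\pi(e)W^+$, which contains $u$. Hence $u$ is a finite sum
$$u=\sum_i\pi(\psi_i)v_i,\qquad v_i\in W,\quad\psi_i\in C_c(G).$$
A vector lies in $W^-$ if and only if it is annihilated by all $\pi(\psi)^tw'$, with $\psi\in C_c(G)$ and $w'\in W^\perp$. By reflexivity, these functionals span a dense subspace of $(W^-)^\perp$. Since $w\in(W^-)^\perp$, the same argument with $\pi(e)^t$ gives a finite sum
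$$w=\sum_j\pi(\psi_j')^tw_j,\qquad w_j\in W^\perp,\quad\psi_j'\in C_c(G).$$
Consequently
$$c(g)=\sum_{i,j}\langle\pi(\psi_j')\pi(g)\pi(\psi_i)v_i,w_j\rangle .$$
But $\langle\pi(\gamma)v_i,w_j\rangle=0$ for every $\gamma\in\Gamma$, because $W$ is $\Gamma$-invariant. Theorem \ref{conv} now gives $c(g)=o(\phi_\nu(g))$ as $g\to\infty$. This contradicts Lemma \ref{growth} with $\nu'=\nu$.
\end{proof}

\subsection{Density and intertwiners}
Call a representation of $G$ \emph{sharp} if it is irreducible and admissible, acts on a reflexive space, and has property $(R_\nu)$ for its own exponent $\nu$. By Theorem \ref{radial}, all Langlands quotients are sharp.

\begin{prop}\label{dense}
Let $(\pi,E)$ and $(\pi',E')$ be sharp, with exponents $\nu$ and $\nu'$.
\begin{enumerate}
\item If $\nu\neq0$, the span of $\pi(\Gamma)$ is strongly dense in the bounded operators on $E$.
\item If $\nu$ and $\nu'$ are not both zero, every bounded $\Gamma$-intertwiner $T:E\to E'$ is a $G$-intertwiner.
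\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $c(g)=\langle\pi(g)u_0,w_0\rangle$ and $(g_n)$ be given by Lemma \ref{growth}. Let $u\in E$ and $w\in E^*$ be $K$-finite. By Lemma \ref{rankone}, there are $\psi_1,\psi_2\in C_c(G)$ with $\pi(\psi_1)=u\otimes w_0$ and $\pi(\psi_2)=u_0\otimes w$. Then $f_g=\psi_1*\delta_g*\psi_2$ satisfies
\begin{equation}\label{one}
\pi(f_g)=c(g)\,u\otimes w .
\end{equation}
By Theorem \ref{conv} and Lemma \ref{growth}, $c(g_n)^{-1}\pi_\Gamma(f_{g_n})$ converges to $u\otimes w$ in the weak operator topology.

The $K$-finite vectors are norm dense in $E$, and also in $E^*$ by reflexivity. So the weak operator closure of the span of $\pi(\Gamma)$ contains every operator of finite rank. It is therefore the whole algebra of bounded operators. A linear space of operators has the same weak and strong closures.

(2) For families of operators $E\to E'$ indexed by $g$, write $X_g\approx Y_g$ if every matrix coefficient of $X_g-Y_g$ is $o(\phi_\nu(g)+\phi_{\nu'}(g))$. We have $T\pi_\Gamma(f_g)=\pi'_\Gamma(f_g)T$. Applying Theorem \ref{conv} to $\pi$ and to $\pi'$, we get
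\begin{equation}\label{approx}
T\pi(f_g)\approx\pi'(f_g)T
\end{equation}
for every choice of $\psi_1,\psi_2$. Fix $h\in G$ and put $\Delta=T\pi(h)-\pi'(h)T$. Use \eqref{approx} first with $\delta_h*\psi_1$ in place of $\psi_1$, and then as it stands:
$$T\pi(h)\pi(f_g)\approx\pi'(h)\pi'(f_g)T\approx\pi'(h)T\pi(f_g).$$
Thus $\Delta\pi(f_g)\approx0$. Replacing $\psi_2$ by $\psi_2*\delta_h$ gives, in the same way, $\pi'(f_g)\Delta\approx0$.

Suppose that $|\nu|\ge|\nu'|$. Choose $\psi_1,\psi_2$ as in \eqref{one}. By Lemma \ref{growth}, $\phi_\nu(g_n)+\phi_{\nu'}(g_n)=O(|c(g_n)|)$. Hence $\Delta\,(u\otimes w)=0$ for all $K$-finite $u$ and $w$, and so $\Delta=0$. If $|\nu'|>|\nu|$, make the corresponding choice for $\pi'$. This gives $(u\otimes w)\,\Delta=0$ for all $K$-finite $u\in E'$ and $w\in(E')^*$, and again $\Delta=0$.
\end{proof}

\subsection{Proof of irreducibility}

\begin{proof}[Proof of Theorem \ref{main}]
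Since $Q\neq G$, the exponent $\nu=\re\lambda$ is nonzero. By Theorem \ref{radial}, $\cH$ has property $(R_\nu)$.

Let $W\neq\cH$ be closed and $\Gamma$-invariant. Then $W^-\neq\cH$, so $W^-\subset\cH_0$ by Theorem \ref{langlands}(1). If we had $W^+=\cH$, then $J=\cH/\cH_0$ would be a quotient of $W^+/W^-$ with exponent $\nu$. Proposition \ref{sandwich} excludes this. Hence $W^+\neq\cH$, and $W\subset W^+\subset\cH_0$. This proves (1). Assertions (2) and (3) follow from Proposition \ref{dense}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dual}]
Every lattice in a simple group is irreducible. By Theorem \ref{langlands}(2), it is enough to consider Langlands quotients. If $Q\neq G$, apply Theorem \ref{main}. If $Q=G$, the representation is unitary and, by assumption, not square integrable. This case is the theorem of Cowling and Steger \cite{CS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{principal}]
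Irreducibility under $\Gamma$ clearly implies irreducibility under $G$. Conversely, assume that $E=L^r(\sigma,\lambda)$ is irreducible under $G$. Choose $s$ in the Weyl group so that $\nu=\re(s\lambda)$ lies in the closed positive chamber. By Theorem \ref{radial}, $E$ has property $(R_\nu)$. We check that its exponent is $\nu$.

The principal series with parameters $(\sigma,\lambda)$ and $(s\sigma,s\lambda)$ have the same character \cite[Proposition 10.18]{Kn}. They therefore have the same composition factors, so the second one is irreducible and infinitesimally equivalent to $E$. Let $Q\supset P$ be the parabolic subgroup whose Levi factor has the roots orthogonal to $\nu$. By induction in stages, the second principal series is $\cH(Q,\tau,s\lambda|_{\fa_Q})$. Here $\tau$ is the principal series of $M_Q$ with parameters $s\sigma$ and $s\lambda|_{\fa\cap\fm_Q}$.

The last parameter is purely imaginary, so $\tau$ is unitary and tempered. It is irreducible, because the representation induced from it is. Thus $E$ is infinitesimally equivalent to an irreducible standard representation, and its exponent is $\nu\neq0$. So $E$ is sharp, and Proposition \ref{dense}(1) shows that it is irreducible under $\Gamma$.
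\end{proof}

\section{Application to $L^p$-boundary representations in higher rank}\label{sec5}

Let $\omega$ be the $K$-invariant probability measure on $G/P$. For $1<p<\infty$, define $t$ by $1/p=1/2+t$. The \emph{$L^p$-boundary representation} is the isometric action on $L^p(G/P,\omega)$ given by
$$v\longmapsto\Big(\frac{dg_*\omega}{d\omega}\Big)^{1/p}\,v\circ g^{-1}.$$
In our notation it is $\pi_{2t\rho}$. For $t>0$ it is standard, with $Q=P$, and we denote its intertwiner by $\cI_t$. In rank one, $\cI_t$ corresponds to the operator used in \cite{BP}, where it is injective for $0<t<1/2$. In higher rank it can have a kernel.

\begin{theorem}\label{boundary}
Let $1<p<\infty$.
\begin{enumerate}
\item For $p\neq2$, the $L^p$-boundary representation of $\Gamma$ is irreducible if and only if $\cI_{|t|}$ is injective.
\item Let $\Gamma$ be any lattice in $\mathrm{SL}_n(\mathbb R)$. Its $L^p$-boundary representation is irreducible if and only if none of the numbers
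$$k\Big(\frac2p-1\Big),\qquad k=1,\dots,n-1,$$
is an odd integer.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $t>0$. By Theorem \ref{langlands}(1), the $K$-finite vectors of $\pi_{2t\rho}$ form an irreducible module if and only if $\cI_t$ is injective. Theorem \ref{principal} with $r=p$ gives the claim. For $t<0$, the dual representation is the $L^q$-boundary representation with $1/q=1/2-t$. Taking annihilators matches the closed $\Gamma$-invariant subspaces of the two.

(2) By Kostant's theorem \cite{Ko}, the spherical principal series of $\mathrm{SL}_n(\mathbb R)$ with parameter $\lambda$ is irreducible if and only if $\lambda(\alpha^\vee)$ is an odd integer for no root $\alpha$. Here $\lambda=(2/p-1)\rho$, and $\rho(\alpha^\vee)$ takes the values $\pm1,\dots,\pm(n-1)$. For $p\neq2$ we conclude by Theorem \ref{principal}. For $p=2$ the representation of $G$ is irreducible, unitary and not square integrable, and \cite{CS} applies.
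\end{proof}

For $\mathrm{SL}_3(\mathbb Z)$ the exceptional exponents are $4/3$ and $4$. For $\mathrm{SL}_4(\mathbb Z)$ they are $4/3$, $3/2$, $3$ and $4$. At an exceptional $p<2$, the proof of Theorem \ref{main}(1) applies without change in $L^p$. It shows that the closure of $\ker\cI_t$ is the largest proper closed $\Gamma$-invariant subspace.

\begin{remark}\label{sharp}
Proposition \ref{sandwich} says nothing about subquotients whose exponent differs from $\nu$, and these can be reducible on $\Gamma$. Let $G=\mathrm{SO}_0(3,1)$, which has no discrete series. The representation $\pi_{-\rho}$ is the action $v\mapsto v\circ g^{-1}$ on $L^2(S^2)$, and its quotient $E$ by the constants is irreducible.

Let $\Gamma$ be a torsion-free cocompact lattice. It has an infinite normal subgroup $\Lambda$ with $\Gamma/\Lambda$ non-amenable \cite{De}. By \cite{LS}, the quotient of hyperbolic space by $\Lambda$ carries a nonconstant bounded harmonic function. Its boundary value is a nonconstant $\Lambda$-invariant function on $S^2$. Hence the $\Lambda$-invariant functions give a nonzero proper closed $\Gamma$-invariant subspace of $E$. The same argument applies to every cocompact lattice, by choosing $\Lambda$ torsion-free.

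Thus Corollary \ref{dual} does not hold for arbitrary Hilbert realizations. We do not know whether Theorem \ref{principal} remains true when $\re\lambda=0$ and $r\neq2$.
\end{remark}

\end{document}
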